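\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}
\usepackage{lmodern}
\usepackage{mathtools}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\bk}{\boldsymbol{k}}
\newcommand{\bl}{\boldsymbol{l}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\orig}{\boldsymbol{0}}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\st}{\,\colon}
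\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{On non-singular Fano varieties with no toric degeneration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct, in each dimension $d\geq 8$, a non-singular Fano variety with very ample anti-canonical divisor whose deformation class has no $\Q$-Gorenstein degeneration to a toric Fano variety. Hence smoothing toric Fano varieties, as is done in the approach to classification via Mirror Symmetry, cannot produce all non-singular Fano varieties. The obstruction comes from Ehrhart theory: we prove that when such a degeneration exists, the Hilbert function of every line bundle counts the lattice points in the dilates of a rational polytope. We also construct non-singular Fano $d$-folds such that, on any log terminal Fano degeneration, all orbits of the automorphism group have codimension at least $\lfloor d/8\rfloor$.
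\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
\subsection{Background and results}
We work over $\C$. By a \emph{Fano variety} we mean a normal projective variety $X$ with at worst log terminal singularities and with $-K_X$ ample. Let $N\cong\Z^d$ be a lattice with dual lattice $M$. A lattice polytope $P\subset N_\R$ with primitive vertices, containing the origin in its interior, determines a toric Fano variety $X_P$, and every toric Fano variety is of this form. Few non-singular Fano varieties are toric, but a great many become toric in a limit.

\begin{defn}\label{defn:degeneration}
Let $X$ be a non-singular Fano variety and let $X_0$ be a Fano variety. We call $X_0$ a \emph{$\Q$-Gorenstein degeneration} of $X$ if there is a flat projective morphism $\pi\colon\cX\to C$ to a non-singular connected curve, whose fibres are normal varieties, such that:
\begin{enumerate}
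\item $K_\cX$ is $\Q$-Cartier;
\item the fibre over some point $0\in C$ is $X_0$; and
\item some fibre is a non-singular Fano variety deformation equivalent to $X$.
\end{enumerate}
Following~\cite{ACC16}, we say that $X$ is of \emph{class TG} if some toric Fano variety is a $\Q$-Gorenstein degeneration of $X$.
\end{defn}
\noindent
By design, these notions depend only on the deformation class of $X$.

Batyrev~\cite{Bat04} proposed using toric degenerations to construct mirrors. Coates--Corti--Galkin--Golyshev--Kasprzyk~\cite{CCGGK13} proposed reversing the process, and so classifying non-singular Fano varieties by means of lattice polytopes and Laurent polynomials. For the resulting classification to be complete, every non-singular Fano variety has to be of class TG. When $-K_X$ is very ample it has even been hoped that the toric variety can be chosen to be Gorenstein; this is recorded by Balletti--Kasprzyk--Nill in~\cite[\S1.2]{BKN22}.

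The evidence is considerable. Toric degenerations have been constructed for Fano threefolds~\cite{ILP13,Pri21}, for many complete intersections in toric varieties~\cite{DH16}, and for spherical varieties~\cite{AB04}. Amongst \emph{singular} Fano varieties there are examples with no $\Q$-Gorenstein toric degeneration, such as the orbifold del Pezzo surfaces with $h^0(-K)=0$ found by Corti--Heuberger~\cite{CH17}. We know of no earlier non-singular example. Our main result provides one:

\begin{thm}\label{thm:main}
For each $d\geq 8$ there exists a $d$-dimensional non-singular Fano variety $X$, with $-K_X$ very ample, which is not of class TG.
\end{thm}

The example is explicit. Let $W$ be the eightfold
\begin{equation}\label{eq:W}
a_1z_1^2+a_2z_2^2+a_3z_3^2=0,\qquad a_1q(x_1)+a_2q(x_2)+a_3q(x_3)=0
\end{equation}
in the toric variety whose weights are given in Table~\ref{tab:weights}. Here each $x_i=(x_{i0},x_{i1},x_{i2})$ is a triple of variables, and $q(x_i):=x_{i0}^2+x_{i1}^2+x_{i2}^2$. Then Theorem~\ref{thm:main} holds with $X=W\times\PP^{d-8}$.

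\begin{table}[tb]
\centering
\begin{tabular}{c|rrr|rrr|rrr}
&$x_{1j}$&$x_{2j}$&$x_{3j}$&$a_1$&$a_2$&$a_3$&$z_1$&$z_2$&$z_3$\\\hline
$h_1$&$1$&$0$&$0$&$-2$&$0$&$0$&$0$&$-1$&$-1$\\
$h_2$&$0$&$1$&$0$&$0$&$-2$&$0$&$-1$&$0$&$-1$\\
$h_3$&$0$&$0$&$1$&$0$&$0$&$-2$&$-1$&$-1$&$0$\\
$\xi$&$0$&$0$&$0$&$1$&$1$&$1$&$0$&$0$&$0$\\
$\eta$&$0$&$0$&$0$&$0$&$0$&$0$&$1$&$1$&$1$
\end{tabular}\vspace{0.5em}
\caption{The weights of the ten-dimensional toric variety $Y$ containing $W$.}
\label{tab:weights}
\end{table}

For Gorenstein toric Fano varieties, that is, for reflexive polytopes, no condition on the family is needed beyond flatness:

\begin{cor}\label{cor:reflexive}
Let $d\geq 8$. No flat projective family over an irreducible variety has amongst its fibres both a Gorenstein toric Fano variety and a non-singular Fano variety deformation equivalent to $W\times\PP^{d-8}$.
\end{cor}

One might try to rescue the situation by admitting a wider class of limits: spherical varieties, say, or varieties with a torus action of complexity one. No class of varieties with orbits of bounded codimension will do:

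\begin{thm}\label{thm:orbits}
Let $c\geq 1$ and $d\geq 8c$, and let the Fano variety $X_0$ be a $\Q$-Gorenstein degeneration of $W^c\times\PP^{d-8c}$. Then every orbit of $\Aut(X_0)$ on $X_0$ has codimension at least $c$.
\end{thm}

\subsection{Ehrhart theory and Mirror Symmetry}\label{subsec:ehrhart}
If $X_P$ is a $\Q$-Gorenstein degeneration of $X$ then $h^0(X,-kK_X)=\abs{kP^*\cap M}$, where $P^*\subset M_\R$ is the dual polytope. This familiar identity is what excludes the surfaces of~\cite{CH17}. We prove that it has an analogue for every line bundle, whether or not that line bundle is nef, or big, or has a $\Q$-Cartier limit on $X_P$:

\begin{thm}\label{thm:ehrhart}
Let $X$ be a non-singular Fano variety of class TG, and let $L\in\Pic(X)$. Then there exists a (possibly empty) rational polytope $Q\subset M_\R$ such that
\[
h^0(X,kL)=\abs{kQ\cap M},\qquad\text{ for all }k\geq 1.
\]
\end{thm}
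\noindent
The eightfold $W$ carries a line bundle $L$ with $h^0(W,kL)=0,2,1,3,2,4,\ldots$ for $k=1,2,3,\ldots$, and no polytope has this Ehrhart function.

Two earlier ideas are important here. First, de~Fernex--Hacon~\cite{dFH11} studied linear systems in families of Fano varieties by running the Minimal Model Program on the total space. Their applications concern terminal fibres. We use the same strategy with a log terminal special fibre, which may then acquire new divisors, and we show that these respect its symmetries. Second, the first equation in~\eqref{eq:W} defines a Fano threefold in $\PP^2\times\PP^2$ with an action of $(\C^*)^2$, whose quotient map to $\PP^1$ has three non-reduced fibres. This feature was exploited by S\"u{\ss}~\cite{Sus13}, and by the work of Ilten--S\"u{\ss}~\cite{IS17} it obstructs \emph{equivariant} normal toric degenerations. The threefold is nevertheless of class TG, since the toric variety $a_1z_1z_2+a_3z_3^2=0$ lies in the same linear system. Our construction twists it over $(\PP^2)^3$ so that the quotient map is given by a complete linear system. It then survives in every degeneration, equivariant or not.

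The conjectural correspondence between Fano varieties and maximally mutable Laurent polynomials~\cite{CKPT21} concerns varieties of class TG. Theorem~\ref{thm:main} shows that this is a real restriction even for non-singular varieties. It also disproves Przyjalkowski's conjecture~\cite{Prz13} that every non-singular Fano variety has a toric Landau--Ginzburg model, when the degeneration in the definition of such a model is taken to be $\Q$-Gorenstein. Finally, it closes the route suggested in~\cite[\S1.2]{BKN22} for transferring the sharp toric bound on $(-K_X)^d$ to all non-singular $X$ with $-K_X$ very ample. It does not contradict that bound; for recent degree bounds obtained by other means see~\cite{JZZ25,BDY26}.

We do not know whether examples exist in dimensions $4\leq d\leq 7$, or with Picard rank one. Nor do we decide whether the quantum period of $W$ arises from some Laurent polynomial.

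\subsection{Overview of the proof}
In~\S\ref{sec:specialising} we attach to a line bundle $L$ on $X$ a sequence of spaces of rational functions on the degeneration $X_0$, of dimensions $h^0(X,kL)$. In~\S\ref{sec:mmp} we identify these with the spaces of sections of the multiples of a single divisor on an equivariant resolution of $X_0$ (Proposition~\ref{prop:limit}). Theorem~\ref{thm:ehrhart} follows at once. In~\S\ref{sec:example} we show that $W$ is Fano and compute the Hilbert function of a line bundle on it. The remaining theorems are deduced in~\S\ref{sec:final}.

\subsection{Notation and terminology}\label{subsec:notation}
Toric varieties are normal. Two non-singular Fano varieties are \emph{deformation equivalent} if they are joined by a chain of smooth projective families of Fano varieties over non-singular connected curves. For a Weil divisor $D$ on a normal variety $Z$ we regard
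\[
H^0(Z,D):=\{s\in\C(Z)^*\st\dv(s)+D\geq 0\}\cup\{0\}
\]
as a space of rational functions. We follow~\cite{KM98} for klt and plt pairs, and for the discrepancy $a(E,Z,\Delta)$. If $D$ is $\Q$-Cartier and $E$ is a prime divisor over $Z$, then $\ord_E(D)$ denotes the coefficient of $E$ in the pull-back of $D$.

The automorphism group of a Fano variety $X_0$ is a linear algebraic group; we write $\Aut^0(X_0)$ for its identity component. This is generated by its one-parameter Lie subgroups, which are divisible. Hence every homomorphism from $\Aut^0(X_0)$ to a finite group is trivial.

\section{Specialising linear systems}\label{sec:specialising}
We begin with families in which nothing degenerates. The following fact is known (compare~\cite{dFH11}); we include the short deduction from the invariance of plurigenera.

\begin{lem}\label{lem:invariance}
Let $\pi\colon\cX\to C$ be a smooth projective family of Fano varieties $X_b$ over a non-singular connected curve, and let $\cL$ be a line bundle on $\cX$. Then $h^0(X_b,\cL|_{X_b})$ is independent of $b\in C$. Moreover, if $X$ and $X'$ are deformation equivalent then there is an isomorphism $\Pic(X)\cong\Pic(X')$ which preserves $h^0$.
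\end{lem}
\begin{proof}
We use the twisted form of Siu's theorem~\cite[Theorem~1]{Pau07}: in a smooth projective family over a disc, if a line bundle $A$ has a smooth metric of semi-positive curvature and $m\geq 1$, then every section of $mK+A$ on the central fibre extends to the family. Over a small disc centred at $b$ the bundle $A:=\cL-mK_\cX$ is relatively ample for $m\gg 0$, and so has such a metric. Thus every section of $\cL|_{X_b}$ extends, and $h^0(X_b,\cL|_{X_b})$ is equal to the rank of $\pi_*\cL$. This proves the first claim, and it applies equally to holomorphic line bundles over a disc $\Delta\subset C$.

The fibres satisfy $H^1(\cO)=H^2(\cO)=0$, and hence so does $\pi^{-1}(\Delta)$. By the exponential sequence, restriction gives an isomorphism from $\Pic(\pi^{-1}(\Delta))=H^2(\pi^{-1}(\Delta),\Z)$ to $\Pic(X_b)=H^2(X_b,\Z)$ for each $b\in\Delta$. The second claim follows by passing along a chain of discs.
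\end{proof}

Now let $\pi\colon\cX\to C$ be as in Definition~\ref{defn:degeneration}. All but finitely many fibres are non-singular Fano varieties deformation equivalent to $X$, so we are free to shrink $C$ about $0$. We always assume that $C$ is affine and that $X_0=\dv(t)$ for some $t\in\cO(C)$. Call a Weil divisor $\cL$ on $\cX$ \emph{horizontal} if none of its components is a fibre. In this case no element of $H^0(\cX,\cL)$ has a pole along $X_0$, and we define the \emph{limit space}
\[
V(\cL):=\{s|_{X_0}\st s\in H^0(\cX,\cL)\}\subset\C(X_0).
\]
The kernel of the restriction map is $tH^0(\cX,\cL)$. Hence $V(\cL)$ is the fibre at $0$ of the locally free sheaf $\pi_*\cO_\cX(\cL)$, and is unchanged on shrinking $C$. Clearly
\begin{equation}\label{eq:multiplicative}
V(\cL_1)\cdot V(\cL_2)\subseteq V(\cL_1+\cL_2).
\end{equation}

\begin{lem}\label{lem:dimensions}
Let $X_0$ be a $\Q$-Gorenstein degeneration of $X$, and let $L_1,\ldots,L_c\in\Pic(X)$. Then the family $\cX\to C$ can be chosen so that it carries horizontal divisors $\cL_1,\ldots,\cL_c$ with
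\[
\dim V(k_1\cL_1+\cdots+k_c\cL_c)=h^0(X,k_1L_1+\cdots+k_cL_c),\qquad\text{ for all }k_1,\ldots,k_c\in\Z.
\]
\end{lem}
\begin{proof}
By Lemma~\ref{lem:invariance} we may suppose that $X$ is the fibre over a point $b\in C$. Since $H^2(X,\cO_X)=0$, the $L_i$ extend to line bundles over a connected \'etale neighbourhood $U$ of $b$. Pull the family back to the normalisation of $C$ in $\C(U)$. The fibres are unaltered and the relative canonical divisor pulls back, so the conditions of Definition~\ref{defn:degeneration} still hold. Represent the extended line bundles by divisors, discard any components which are fibres, and let $\cL_i$ be the closures. By Lemma~\ref{lem:invariance} the rank of $\pi_*\cO_\cX(\sum k_i\cL_i)$ is $h^0(X,\sum k_iL_i)$.
\end{proof}

\section{Describing the limit spaces via the Minimal Model Program}\label{sec:mmp}
A horizontal divisor $\cL$ need not be $\Q$-Cartier, and $V(\cL)$ need not be a complete linear system on $X_0$. In this section we show that it becomes complete on a suitable resolution, simultaneously for all multiples of $\cL$. Set $G:=\Aut^0(X_0)$. We do not assume that $G$ acts on $\cX$.

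\begin{prop}\label{prop:limit}
There exists a $G$-equivariant projective resolution $\tX\to X_0$ with the following property. For each horizontal divisor $\cL$ on $\cX$ there is an integral divisor $\tD$ on $\tX$ such that
\[
V(k\cL)=H^0(\tX,k\tD),\qquad\text{ for all }k\geq 1.
\]
\end{prop}

\subsection{Choosing the resolution}\label{subsec:resolution}
Since $X_0$ is log terminal, only finitely many exceptional divisors $E$ over $X_0$ satisfy $a(E,X_0)\leq 0$; see~\cite[Proposition~2.36]{KM98}. The group $G$ permutes them and therefore, by~\S\ref{subsec:notation}, fixes each one. Any such $E$ is extracted by repeatedly blowing up its centre~\cite[Lemma~2.45]{KM98}, and these centres are $G$-invariant. We do this for each $E$ in turn, and then take an equivariant resolution~\cite[Chapter~3]{Kol07}. The result is a $G$-equivariant projective resolution $\tX\to X_0$ such that:
\begin{equation}\label{eq:extracted}
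\text{every prime divisor $E$ over $X_0$ with $a(E,X_0)\leq 0$ is a divisor on $\tX$.}
\end{equation}

\subsection{Making the divisor nef}\label{subsec:nef}
If $H^0(\cX,k\cL)=0$ for all $k\geq 1$ then Proposition~\ref{prop:limit} holds with $-\tD$ any ample divisor. Hence we assume that $\cL\sim_\Q\mathcal{N}$ for some effective $\Q$-divisor $\mathcal{N}$.

The fibre $X_0$ is a log terminal Cartier divisor and $K_\cX$ is $\Q$-Cartier, so by inversion of adjunction~\cite[Theorem~5.50]{KM98} the pair $(\cX,X_0)$ is plt near $X_0$. After shrinking $C$ it is plt everywhere, and $-K_\cX$ is ample. Let $\Theta$ be $1/m$ times a general member of $\abs{-mK_\cX}$, where $m\geq 2$ is such that this linear system is free. Then
\begin{equation}\label{eq:theta}
(\cX,X_0+\Theta)\text{ is plt},\qquad\lfloor\Theta\rfloor=0,\qquad K_\cX+X_0+\Theta\sim_\Q 0.
\end{equation}

We use two results of Birkar--Cascini--Hacon--McKernan~\cite[Corollary~1.4.3 and Theorem~1.2]{BCHM10}: a klt pair has a small projective $\Q$-factorialisation; and a klt pair, projective over a base, with big boundary and pseudo-effective log canonical divisor has a log terminal model over that base. Apply the first to $\cX$. On the resulting variety apply the second to the transform of $\Theta+\delta\mathcal{N}$, where $\delta>0$ is small and rational. Since $K_\cX+\Theta+\delta\mathcal{N}\sim_\Q\delta\cL$, we obtain a birational map
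\[
\cX\dashrightarrow\cX'
\]
over $C$ which extracts no divisors, with $\cX'$ $\Q$-factorial and projective over $C$. The transform $\cL'$ of $\cL$ is nef over $C$ and, because the passage to the log terminal model is $\cL$-negative,
\begin{equation}\label{eq:same_sections}
H^0(\cX,k\cL)=H^0(\cX',k\cL'),\qquad\text{ for all }k\geq 1.
\end{equation}
The fibre $X_0'=\dv(t)$ of $\cX'$ over $0$ is non-zero, and is the push-forward of $X_0$. Hence it is a prime Cartier divisor, birational to $X_0$. We now fix $\cX'$.

\begin{lem}\label{lem:fibre}
The variety $X_0'$ is normal, and every prime divisor on $X_0'$ is a divisor on $\tX$.
\end{lem}
\begin{proof}
Let $\Theta$ be any effective $\Q$-divisor satisfying~\eqref{eq:theta}, and let $\Theta'$ be its transform on $\cX'$. The divisors $K_\cX+X_0+\Theta$ and $K_{\cX'}+X_0'+\Theta'$ are the same rational multiple of the divisor of the same rational function. Hence they have the same pull-back $K_\cZ+S+\Theta_\cZ$ to a common log resolution $\cZ$, where $S$ denotes the transform of $X_0$. In particular the two pairs have the same discrepancies. Every divisor other than $S$ has discrepancy greater than $-1$, so $(\cX',X_0'+\Theta')$ is plt. By~\cite[Proposition~5.51]{KM98} it follows that $X_0'$ is normal.

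Both $X_0$ and $X_0'$ are normal Cartier divisors. By adjunction, $K_S+\Theta_\cZ|_S$ is the pull-back of $K_{X_0}+\Theta|_{X_0}$ and also the pull-back of $K_{X_0'}+\Theta'|_{X_0'}$. Let $E$ be a prime divisor on $X_0'$. Since $\Theta'|_{X_0'}$ is effective,
\[
a(E,X_0,\Theta|_{X_0})=a(E,X_0',\Theta'|_{X_0'})\leq 0.
\]
This holds for every choice of $\Theta$. As $\abs{-mK_\cX}$ is free, we can choose $\Theta$ so that it does not contain the centre of $E$ on $X_0$. The left-hand side is then $a(E,X_0)$, and~\eqref{eq:extracted} applies.
\end{proof}

Since $X_0'$ is Cartier, $\cX'$ is non-singular at each non-singular point of $X_0'$. By Lemma~\ref{lem:fibre} the remaining points have codimension at least two in $X_0'$. Hence $D:=\cL'|_{X_0'}$ is an \emph{integral} Weil divisor on $X_0'$. It is $\Q$-Cartier because $\cL'$ is.

\begin{lem}\label{lem:complete}
With notation as above, $V(k\cL)=H^0(X_0',kD)$ for all $k\geq 1$.
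\end{lem}
\begin{proof}
The pair $(\cX',\Theta')$ is klt. On a klt variety the sheaf associated to a $\Q$-Cartier Weil divisor is Cohen--Macaulay~\cite[Corollary~5.25]{KM98}. Hence $\cO_{\cX'}(k\cL')$ is Cohen--Macaulay, and so is its restriction to $X_0'$. This restriction agrees with $\cO_{X_0'}(kD)$ on the non-singular locus of $X_0'$, and therefore everywhere. We obtain the exact sequence
\[
0\to\cO_{\cX'}(k\cL')\xrightarrow{\ t\ }\cO_{\cX'}(k\cL')\to\cO_{X_0'}(kD)\to 0.
\]
As $\Theta'$ is big over $C$, we can write $\Theta'\sim_\Q A+B$ with $A$ ample and $B$ effective. For small rational $\varepsilon>0$ the boundary $\Gamma:=(1-\varepsilon)\Theta'+\varepsilon B$ is klt, and $k\cL'-(K_{\cX'}+\Gamma)\sim_\Q k\cL'+\varepsilon A$ is ample over $C$. Since $C$ is affine, Kawamata--Viehweg vanishing~\cite[Theorem~1-2-5]{KMM87} gives $H^1(\cX',\cO_{\cX'}(k\cL'))=0$. Thus restriction maps $H^0(\cX',k\cL')$ onto $H^0(X_0',kD)$, and the result follows from~\eqref{eq:same_sections}.
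\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
Set $\tD:=\sum_E\lceil\ord_E(D)\rceil E$, where $E$ ranges over the prime divisors on $\tX$. If $s\in H^0(X_0',kD)$ then $\ord_E(s)\geq-k\ord_E(D)$ for every divisor $E$ over $X_0'$, and so $s\in H^0(\tX,k\tD)$. Conversely, by Lemma~\ref{lem:fibre} each prime divisor on $X_0'$ occurs on $\tX$, and since $D$ is integral it has the same coefficient in $D$ as in $\tD$. Hence $H^0(\tX,k\tD)=H^0(X_0',kD)$. Now apply Lemma~\ref{lem:complete}.
\end{proof}

\subsection{Consequences}
\begin{proof}[Proof of Theorem~\ref{thm:ehrhart}]
Let $X_0$ be a toric Fano variety which is a $\Q$-Gorenstein degeneration of $X$. By Lemma~\ref{lem:dimensions} and Proposition~\ref{prop:limit} there is a divisor $\tD$ on $\tX$ with $h^0(X,kL)=h^0(\tX,k\tD)$ for all $k\geq 1$. The torus of $X_0$ is contained in $G$, so $\tX$ is a projective toric variety. Hence $\tD$ is linearly equivalent to a torus-invariant divisor $\sum b_\rho D_\rho$, where $\rho\in N$ ranges over the primitive generators of the rays of the fan. Take
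\[
Q:=\{y\in M_\R\st\langle y,\rho\rangle\geq-b_\rho\text{ for every }\rho\}.\qedhere
\]
\end{proof}

When $X_0$ is not toric, the following two properties take the place of the polytope.

\begin{cor}\label{cor:properties}
Let $\cL$ be a horizontal divisor on $\cX$.
\begin{enumerate}
\item\label{item:normal}
If $s\in\C(X_0)$ satisfies $s^n+b_1s^{n-1}+\cdots+b_n=0$, where $b_j\in V(j\cL)$, then $s\in V(\cL)$.
\item\label{item:invariant}
For each $g\in G$ there exists $\chi\in\C(X_0)^*$ such that $g^*V(k\cL)=\chi^kV(k\cL)$ for all $k\geq 1$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\tD$ be as in Proposition~\ref{prop:limit}. If $\ord_E(s)<-\ord_E(\tD)$ for some prime divisor $E$ on $\tX$, then $s^n$ has smaller order along $E$ than every other term of the equation, which is impossible. This proves~\eqref{item:normal}. Since $X_0$ is Fano we have $H^1(\tX,\cO_{\tX})=H^1(X_0,\cO_{X_0})=0$. Hence $\Pic(\tX)$ embeds in $H^2(\tX,\Z)$, on which the connected group $G$ acts trivially. Thus $g^*\tD=\tD-\dv(\chi)$ for some $\chi$, and~\eqref{item:invariant} follows.
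\end{proof}

\section{Constructing the eightfold}\label{sec:example}
\subsection{The anti-canonical divisor}
Give $(\C^3\setminus\{\orig\})^5$ the coordinates $(x_1,x_2,x_3,a,z)$, and let $Y$ be its quotient by the free action of $(\C^*)^5$ with weights as in Table~\ref{tab:weights}. Explicitly, $(\lambda_1,\lambda_2,\lambda_3,\mu,\nu)$ acts by
\begin{equation}\label{eq:action}
x_i\mapsto\lambda_ix_i,\qquad a_i\mapsto\frac{\mu}{\lambda_i^2}\,a_i,\qquad z_i\mapsto\frac{\nu\lambda_i}{\lambda_1\lambda_2\lambda_3}\,z_i.
\end{equation}
Then $Y$ is the fibre product of two $\PP^2$-bundles over $(\PP^2)^3$, and $h_1,h_2,h_3,\xi,\eta$ is a basis of $\Pic(Y)$. Writing $h:=h_1+h_2+h_3$, we have
\[
\deg x_{ij}=h_i,\qquad\deg a_i=\xi-2h_i,\qquad\deg z_i=\eta-h+h_i.
\]
Set $m_i:=a_iz_i^2$. The two equations in~\eqref{eq:W} are homogeneous, of degrees
\[
F:=\deg m_i=\xi+2\eta-2h\qquad\text{ and }\qquad\xi
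\]
respectively. Let $\hW\subset(\C^3\setminus\{\orig\})^5$ be their zero locus, so that $W=\hW/(\C^*)^5$. We use the same notation for a class on $Y$ and its restriction to $W$, and we regard sections on $W$ as homogeneous regular functions on $\hW$.

\begin{lem}\label{lem:fano}
$W$ is a non-singular Fano variety of dimension eight, and $-K_W$ is very ample.
\end{lem}
\begin{proof}
The first equation does not involve the $x_{ij}$, and its partial derivatives $z_i^2$ with respect to the $a_i$ never all vanish. The partial derivatives $2a_ix_{ij}$ of the second equation with respect to the $x_{ij}$ never all vanish. Hence the two differentials are everywhere independent, and $W$ is non-singular of dimension eight. Both equations are linear in $a$, so forgetting $a$ maps $W$ onto a $\PP^2$-bundle over $(\PP^2)^3$ with fibres which are points or lines. Hence $W$ is connected.

Adding the degrees of the variables gives $-K_Y=3\xi+3\eta-h$. By adjunction,
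\[
-K_W=(3\xi+3\eta-h)-F-\xi=\xi+\eta+h.
\]
The class $\xi$ is generated by the sections $a_ix_{ij}^2$. The class $\eta$ is generated by the sections $z_1x_{2j}x_{3l}$, $z_2x_{1j}x_{3l}$, and $z_3x_{1j}x_{2l}$. Together they embed each fibre $\PP^2\times\PP^2$ of $Y\to(\PP^2)^3$, whilst $h$ is pulled back from a very ample class on the base. Hence $\xi+\eta+h$ is very ample on $Y$.
\end{proof}

\subsection{Counting sections}
The sections $m_1,m_2,m_3$ sum to zero on $W$, so they span a pencil with three non-reduced members. The purpose of the weights is to make this pencil and all its multiples complete. Let $\Pi:=\{\gamma\in\C^3\st\gamma_1+\gamma_2+\gamma_3=0\}$.

\begin{lem}\label{lem:pencil}
For each $n\geq 0$, the map $p\mapsto p(m_1,m_2,m_3)$ is an isomorphism from the space of forms of degree $n$ on $\Pi$ to $H^0(W,nF)$.
\end{lem}
\begin{proof}
Write $\one:=(1,1,1)$, and fix $x^0=(x_1^0,x_2^0,x_3^0)$ with $x_i^0\neq\orig$ and $q(x_i^0)=0$ for each $i$. For every $\gamma\in\Pi\setminus\{\orig\}$ the point $(x^0,\gamma,\one)$ lies in $\hW$, and $m_i=\gamma_i$ there. Hence the map is injective.

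Let $s\in H^0(W,nF)$ and set $p(\gamma):=s(x^0,\gamma,\one)$. This is regular on $\Pi\setminus\{\orig\}$ and homogeneous of degree $n$, so is a form of degree $n$. Fix $\gamma\in\Pi$ with $\gamma_1\gamma_2\gamma_3\neq 0$. By~\eqref{eq:action} the element $(\lambda,\lambda,\lambda,\lambda^2,\lambda^2)$ multiplies $x$ by $\lambda$ and fixes $a$ and $z$. In particular it acts trivially on functions of degree $nF$. Hence $x\mapsto s(x,\gamma,\one)$ is a regular function on
\[
\{x\in\PP^8\st\gamma_1q(x_1)+\gamma_2q(x_2)+\gamma_3q(x_3)=0,\ x_i\neq\orig\text{ for }i=1,2,3\}.
\]
This is the complement of a subset of codimension three in a non-singular quadric, so the function is constant, with value $p(\gamma)$. Thus $s$ and $p(m_1,m_2,m_3)$ agree wherever $z=\one$ and $a_1a_2a_3\neq 0$. They have the same degree, and by~\eqref{eq:action} every orbit in the dense open set $\{m_1m_2m_3\neq 0\}$ contains such a point. Hence they are equal.
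\end{proof}

\begin{prop}\label{prop:hilbert}
Let $L:=2F-\deg(z_1z_2z_3)=2\xi+\eta-2h$. Then for all $k\geq 0$,
\[
h^0(W,kL)=\varphi(k),\qquad\text{ where }\varphi(k):=2k+1-3\left\lceil\frac{k}{2}\right\rceil.
\]
\end{prop}
\begin{proof}
Multiplication by $(z_1z_2z_3)^k$ and Lemma~\ref{lem:pencil} identify $H^0(W,kL)$ with the space of forms $p$ of degree $2k$ on $\Pi$ such that
\begin{equation}\label{eq:regular}
\frac{p(m_1,m_2,m_3)}{(z_1z_2z_3)^k}\quad\text{ is regular on }\hW.
\end{equation}
We claim that~\eqref{eq:regular} holds if and only if $(\gamma_1\gamma_2\gamma_3)^{\lceil k/2\rceil}$ divides $p$. This is sufficient because $z_i^2$ divides $m_i$.

For necessity, write $p=\gamma_1^ep'$ with $p'(0,1,-1)\neq 0$, and consider the point of $\hW$ given by $x=x^0$, $a=(1,1,-1)$, and $z=(0,1,1)$. By the calculation in the proof of Lemma~\ref{lem:fano}, $dz_1$ is independent of the differentials of the two equations. So $z_1$ is a local coordinate on $\hW$ at this point. Since $(m_1,m_2,m_3)=(0,1,-1)$ there, the function in~\eqref{eq:regular} is a unit times $z_1^{2e-k}$. Hence $e\geq k/2$. By symmetry the same holds for $\gamma_2$ and $\gamma_3$, which proves the claim.

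We are left with the space of binary forms of degree $2k-3\lceil k/2\rceil\geq-1$, and this has dimension $\varphi(k)$.
\end{proof}
\noindent
We shall use the values
\begin{equation}\label{eq:values}
\varphi(1)=0,\qquad\varphi(3)=1,\qquad\varphi(2k)=k+1.
\end{equation}

\section{Excluding degenerations}\label{sec:final}
Let $X:=W^c\times\PP^{d-8c}$, and let $L_i$ be the pull-back of $L$ from the $i$-th factor. By Lemma~\ref{lem:fano}, $X$ is a non-singular Fano variety with $-K_X$ very ample. By Proposition~\ref{prop:hilbert} and the K\"unneth formula,
\begin{equation}\label{eq:kunneth}
h^0(X,k_1L_1+\cdots+k_cL_c)=\varphi(k_1)\cdots\varphi(k_c),\qquad\text{ for all }k_1,\ldots,k_c\geq 0.
\end{equation}

\subsection{The toric case}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c=1$ and suppose that $X$ is of class TG. By Theorem~\ref{thm:ehrhart} there is a rational polytope $Q$ with $\abs{kQ\cap M}=\varphi(k)$ for all $k\geq 1$. Since $\varphi$ grows linearly, $Q$ is a line segment. By~\eqref{eq:values} the segment $2Q$ has lattice length one and contains two lattice points $u$ and $v$, which must therefore be its vertices. There is also a lattice point $w\in 3Q$, and
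\[
2w\in 6Q\cap M=\{3u,\,2u+v,\,u+2v,\,3v\}.
\]
In the first two cases $w-u$ is a vertex of $Q$; in the last two cases $w-v$ is a vertex of $Q$. So $Q$ contains a lattice point, contradicting $\varphi(1)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:reflexive}]
Given such a family, join the two points of the base by an irreducible curve and pull back to its normalisation. Being a normal Gorenstein variety is an open condition on the fibres, so after removing finitely many points of the curve we may assume that it holds for all of them. The total space is then normal and Gorenstein. Hence $W\times\PP^{d-8}$ is of class TG, which we have just shown to be false.
\end{proof}

\subsection{The general case}
\begin{proof}[Proof of Theorem~\ref{thm:orbits}]
Choose $\cL_1,\ldots,\cL_c$ as in Lemma~\ref{lem:dimensions}. For $\bk\in\Z_{\geq 0}^c$ write $V_{\bk}:=V(\sum k_i\cL_i)$; its dimension is given by~\eqref{eq:kunneth}. Let $e_1,\ldots,e_c$ be the standard basis of $\Z^c$. For each $i$ pick a basis $u_i,v_i$ of $V_{2e_i}$ and a generator $w_i$ of $V_{3e_i}$, and set
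\[
f_i:=v_i/u_i\in\C(X_0).
\]
We shall prove that $f_1,\ldots,f_c$ are $G$-invariant and algebraically independent. A general orbit of $G$ then has codimension at least $c$. The theorem follows, since general orbits have the largest dimension and $G$ has finite index in $\Aut(X_0)$.

We begin with invariance. Since $f_i$ is not constant, the four cubic monomials in $u_i,v_i$ are linearly independent. By~\eqref{eq:multiplicative} and~\eqref{eq:values} they form a basis of $V_{6e_i}$. Hence
\begin{equation}\label{eq:cubic}
w_i^2=R_i(u_i,v_i)
\end{equation}
for some non-zero binary cubic form $R_i$. Suppose that $R_i$ has a repeated factor, so that $w_i^2=\ell^2\ell'$ with $\ell,\ell'\in V_{2e_i}$. Then $(w_i/\ell)^2\in V_{2e_i}$, and Corollary~\ref{cor:properties}\eqref{item:normal} gives $w_i/\ell\in V_{e_i}$. But $V_{e_i}=0$. Hence $R_i$ has three distinct roots in $\PP^1$.

Let $g\in G$. By Corollary~\ref{cor:properties}\eqref{item:invariant} we can write
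\[
g^*u_i=\chi^2u',\qquad g^*v_i=\chi^2v',\qquad g^*w_i=\alpha\chi^3w_i,
\]
where $u',v'$ is a basis of $V_{2e_i}$ and $\alpha\in\C^*$. Applying $g^*$ to~\eqref{eq:cubic} gives $R_i(u',v')=\alpha^2R_i(u_i,v_i)$. Thus $g^*f_i=v'/u'$ is obtained from $f_i$ by a M\"obius transformation which permutes the roots of $R_i$. This defines a homomorphism from $G$ to the stabiliser of three points in $\PGL_2(\C)$, which is finite. By~\S\ref{subsec:notation} the homomorphism is trivial, and so $f_i$ is $G$-invariant.

Now suppose that some $f_j$ is algebraic over the field generated by the others. The same is then true of $y:=w_j^2/u_j^3=R_j(1,f_j)$, so that
\[
p_0y^n+p_1y^{n-1}+\cdots+p_n=0,
\]
where $n\geq 1$, each $p_r$ is a polynomial in the $f_i$ with $i\neq j$, and $p_0\neq 0$ in $\C(X_0)$. After multiplying by a monomial in the $u_i$ with $i\neq j$, we may assume that all the $p_r$ lie in a single space $V_{\bl}$ with $l_j=0$. Set $s:=p_0w_j/u_j$. Then $s^2=p_0^2u_jy$, and multiplying our equation by $p_0^{2n-1}u_j^n$ yields
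\[
s^{2n}+\sum_{r=1}^n\left(p_rp_0^{2r-1}u_j^r\right)s^{2n-2r}=0.
\]
By~\eqref{eq:multiplicative} the bracketed coefficient lies in $V_{2r(\bl+e_j)}$. Hence $s\in V_{\bl+e_j}$ by Corollary~\ref{cor:properties}\eqref{item:normal}. The $j$-th entry of $\bl+e_j$ is $1$, so this space is zero by~\eqref{eq:kunneth}. Since $s\neq 0$ we have a contradiction.
\end{proof}

\subsection{A nine-dimensional variant}
The second equation in~\eqref{eq:W} serves only to lower the dimension. The first equation alone defines a non-singular hypersurface $W'\subset Y$, with $-K_{W'}=2\xi+\eta+h$ very ample. Lemma~\ref{lem:pencil} and Proposition~\ref{prop:hilbert} hold for $W'$ by the same proofs, with $\PP^8$ in place of the quadric. Hence the results of this section hold for $(W')^c$. The bound on the codimension is now attained, by the trivial degeneration, because an eight-dimensional subtorus of the torus of $Y$ acts faithfully on $W'$.

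This variant also shows that normality of the limit cannot be dropped. The pencil $m_1+m_2+tm_3=0$ degenerates $W'$ to the hypersurface $a_1z_1^2+a_2z_2^2=0$. This is Gorenstein, has ample anti-canonical divisor, and has a dense torus orbit, but it is singular along the divisor $z_1=z_2=0$.

\end{document}
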